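\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CBbb}{\mathbb C}
\newcommand{\HBbb}{\mathbb H}
\newcommand{\QBbb}{\mathbb Q}
\newcommand{\ZBbb}{\mathbb Z}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ncal}{\mathcal N}
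\newcommand{\Ocal}{\mathcal O}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\tfrak}{\mathfrak t}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\PSp}{\mathsf{PSp}}
\newcommand{\PSO}{\mathsf{PSO}}
\newcommand{\Spin}{\mathsf{Spin}}
\DeclareMathOperator{\nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title[Spectral data and the Dynkin index]{Spectral data, the Dynkin index, and the integral Hodge conjecture for Hitchin fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H60; Secondary 14C30, 14H40, 14K12}

\begin{abstract}
Let $G$ be a simple, simply connected group which is not of type $A$ or $C$, and let $X$ be any curve of genus at least two. We prove that every homomorphism from a very general fiber of the Hitchin map to a Jacobian pulls the theta divisor back to a multiple of $d(G)$ times the basic polarization. Here $d(G)\in\{2,6,12,60\}$ is the Dynkin index of $G$, and the usual spectral curves attain this value. Dually, the integral Hodge conjecture for one-cycles fails on the very general Hitchin fiber of the Langlands dual group, with defect exactly $\ZBbb/d(G)$. The proof rests on a new divisibility criterion for degenerating abelian varieties, which is valid modulo any prime power.
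\end{abstract}

\maketitle

\section{Results}

Fix a smooth complex projective curve $X$ of genus $g\geq 2$ and a simple, simply connected complex group $G$. Let
$$
\Bcal=\bigoplus_i H^0(X,K_X^{d_i})
$$
be the Hitchin base, and $\Bcal^\circ\subset\Bcal$ the complement of the discriminant. For $b\in\Bcal^\circ$, the fiber of the Hitchin map is a torsor over an abelian variety $A_b$. It carries a basic polarization $\theta\in H^2(A_b,\ZBbb)$, induced by the ample generator of the Picard group of the stack of $G$-bundles. For spin groups, $\theta$ is the Pfaffian class.

The purpose of \emph{spectral data} is to express $A_b$ in terms of line bundles on a curve. For $\SL(n)$ and $\Sp(2m)$, the variety $A_b$ lies in the Jacobian of a spectral curve $S$, and the theta divisor $\Theta_S$ restricts to $\theta$ (see \cite{Hitchin:87,BNR}). For $\Spin(N)$, Mukhopadhyay and Wentworth \cite{MW} show that
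$$
A_b=K(S,\overline S)\times_{J_2(\overline S)}J_2(X)\ ,
$$
for both twisted and untwisted spin bundles. Here $K(S,\overline S)$ is the kernel of the norm map for the natural double cover $S\to\overline S$, and $J_2$ denotes the two-torsion of the Jacobian. In this case the line bundle on $S$ only records the underlying orthogonal bundle, and for $N\geq 7$ the pullback of $\Theta_S$ is $2\theta$. One may ask whether some other curve does better, and what the best possible curve is for an exceptional group. The aim of this paper is to answer both questions.

The relevant number is the \emph{Dynkin index} $d(G)$, the greatest common divisor of the Dynkin indices of the representations of $G$ (cf.\ \cite{KNR,LS}):
$$
\begin{array}{c|ccccc}
G & \SL(n),\ \Sp(2m) & \Spin(N)\ (N\geq 7),\ G_2 & F_4,\ E_6 & E_7 & E_8\\ \hline
d(G) & 1&2&6&12&60
\end{array}
$$
Below, $C$ is an arbitrary smooth connected projective curve, which need not be related to $X$, and $\Theta_C$ is the class of the theta divisor of $J(C)$. A point is \emph{very general} if it lies outside a countable union of proper subvarieties.

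\begin{theorem}[{\sc Optimal Spectral Data}]\label{thm:main}
Suppose $G$ is not of type $A$ or $C$, and let $b\in\Bcal$ be very general. Then for every curve $C$ and every homomorphism $u:A_b\to J(C)$,
$$
u^\ast\Theta_C\in d(G)\,\ZBbb\,\theta\ .
$$
The class $d(G)\theta$ is attained by a spectral curve.
\end{theorem}

No genericity is imposed on $X$, and genus two is allowed. The last assertion of the theorem is well known (cf.\ Kanev \cite{Kanev} and Lange--Pauly \cite{LP}); the new part is the divisibility.

By Donagi--Pantev \cite{DP}, the dual abelian variety $A_b^\vee$ is the neutral component of a Hitchin fiber for the Langlands dual group ${}^LG$. For $\Spin(2m)$ and $\Spin(2m+1)$ these are the fibers for $\PSO(2m)$ and $\PSp(2m)$, and the duality is made explicit in \cite{MW}. Theorem \ref{thm:main} determines their curve classes.

\begin{corollary}[{\sc Integral Hodge Conjecture}]\label{cor:hodge}
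Under the hypotheses of Theorem \ref{thm:main},
$$
\frac{\{\text{Hodge classes in } H_2(A_b^\vee,\ZBbb)\}}{\{\text{classes of algebraic one-cycles}\}}\simeq \ZBbb/d(G)\ .
$$
\end{corollary}

\begin{corollary}\label{cor:factor}
Under the same hypotheses, let $\ell$ be a prime dividing $d(G)$, and $A'$ any abelian variety. Every isogeny from $A_b\times A'$ to a product of Jacobians has degree divisible by $\ell$. In particular, for $N\geq7$ the very general spin Hitchin fiber is not a direct factor of a product of Jacobians.
\end{corollary}

The first abelian varieties violating the integral Hodge conjecture were found by Engel, de Gaay Fortman and Schreieder \cite{EGFS}. They proved that curves on a very general principally polarized abelian variety of dimension at least four are even multiples of the minimal class. In \cite{EGFS6} they showed that in dimension six the least algebraic multiple is six, so that Kanev's $E_6$ construction is optimal there. Engel and Schreieder \cite{ES} obtained divisibility by any given prime in large dimension. These papers use principally polarized degenerations whose vanishing cycles realize a regular matroid, and they detect divisibility by primes.

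For Theorem \ref{thm:main} we need a criterion of a different kind. The vanishing cycles we use span a sublattice which is not saturated, and for $E_7$ and $E_8$ we have to detect divisibility by four. For a prime power $q$, let $\kappa$ be the least integer such that $(\zeta-1)^\kappa=0$ in the ring $(\ZBbb/q)[\zeta]/(\zeta^q-1)$, and set $e(q)=\binom{\kappa+2}{3}$. One has $\kappa=q$ if $q$ is prime, and $\kappa=6$ if $q=4$. Thus
\begin{equation}\label{eqn:e}
e(2)=4\ ,\quad e(3)=10\ ,\quad e(4)=56\ ,\quad e(5)=35\ .
\end{equation}

Let $B$ be a smooth irreducible variety, and $\Acal\to B^\circ$ an abelian scheme over a dense open subset. Suppose that near a point $o\in B$ the complement of $B^\circ$ is given by $t_1\cdots t_n=0$, where the $t_s$ are part of a system of coordinates. Let $\Gamma$ be the first integral homology of a fiber near $o$. We assume that the monodromy around $t_s=0$ has the form
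\begin{equation}\label{eqn:monodromy}
x\longmapsto x\pm v_s(x)\,a_s\ ,\qquad a_s\in\Gamma\ ,\quad v_s\in\Hom(\Gamma,\ZBbb)\ ,
\end{equation}
where the $v_s$ are linearly independent and $v_s(a_{s'})=0$ for all $s,s'$.

\begin{theorem}[{\sc Divisibility}]\label{thm:criterion}
Assume that $(v_s)_{s\in I}:\Gamma\to\ZBbb^I$ is surjective whenever $|I|\leq e(q)$. Let $a,\eta\in\Gamma$ satisfy
$$
qa\in\ZBbb a_1+\cdots+\ZBbb a_n\ ,\qquad v_s(\eta)\equiv 0\pmod q\quad\text{for all } s\ .
$$
Let $\psi$ be a monodromy invariant class in the second cohomology of the fibers of $\Acal$ which, on a very general fiber, is of the form $u^\ast\Theta_C$ for a homomorphism $u$ to a Jacobian. Then $\psi(a,\eta)\equiv0\pmod q$.
\end{theorem}

We have made no attempt to optimize $e(q)$, since the values \eqref{eqn:e} suffice in every genus.

The argument runs as follows. As in \cite{EGFS}, we degenerate $C$ together with the abelian variety. If the class $\eta$ mod $q$ extended to a nodal limit of $C$ over $o$, it would pair trivially with $a$, which comes from the dual graph. The hypothesis gives such an extension only outside a set of large codimension. Moreover, $C$ exists only after a base change over which we have no control. To deal with this we make \emph{all} finite base changes at once. Bhatt \cite{Bhatt} observed that the constant sheaf on the resulting scheme is perverse up to a shift. In Section \ref{sec:lefschetz} we use this idea to prove a local Lefschetz lemma, and in Section \ref{sec:criterion} we deduce Theorem \ref{thm:criterion}. In Section \ref{sec:degenerate} we find the required degenerations near a point of $\Bcal$ where the cameral cover splits into copies of $X$. The prime powers $q$ appear there as coefficients of the coroot of the highest root. The corollaries are proved in Section \ref{sec:duality}.

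\section{Preliminaries}

\subsection{Cameral covers}\label{sec:cameral}

Let $T\subset G$ be a maximal torus, with Lie algebra $\tfrak$ and Weyl group $W$. The cocharacter lattice $\Lambda$ of $T$ is the coroot lattice. We normalize the invariant form $(\, ,\,)$ on $\Lambda$ so that the coroots of long roots have square length $2$.

We identify $\Bcal$ with the space of sections of $(K_X\otimes\tfrak)/W$. The \emph{cameral cover} $\pi:\widetilde X_b\to X$ is the preimage of $b$ in the total space of $K_X\otimes\tfrak$. The set $\Bcal^\circ$ consists of those $b$ whose discriminant has simple zeros. For such $b$ the curve $\widetilde X_b$ is smooth and connected, and by \cite{DG,DP},
$$
A_b=H^1\bigl(X,(\pi_\ast T)^W\bigr)\ ,
$$
where $W$ acts on both $\widetilde X_b$ and $T$. The inclusion $(\pi_\ast T)^W\subset\pi_\ast T$ and the norm in the opposite direction give homomorphisms
$$
\iota:A_b\lra J(\widetilde X_b)\otimes\Lambda\ ,\qquad J(\widetilde X_b)\otimes\Lambda\lra A_b\ ,
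$$
whose compositions are $|W|$ and $\nm:=\sum_{w\in W}w$. Set $H=H_1(\widetilde X_b,\ZBbb)\otimes\Lambda$ and $\Gamma=H_1(A_b,\ZBbb)$. By means of $\iota$ we then have
\begin{equation}\label{eqn:sandwich}
\nm(H)\subset\Gamma\subset H^W\ .
\end{equation}
Let $\langle\, ,\,\rangle$ be the alternating form on $H$ given by the intersection form and $(\, ,\,)$, and define
\begin{equation}\label{eqn:theta}
\theta(x,y)=|W|^{-1}\langle x,y\rangle\ ,\qquad x,y\in\Gamma\ .
\end{equation}

\subsection{Spectral curves}

The Dynkin index $d_V$ of a representation $V$ is defined by $\sum_\mu\mu(\lambda)\mu(\lambda')=d_V(\lambda,\lambda')$, the sum being over the weights of $V$ with multiplicity. A weight $\mu$ gives a homomorphism $\mu\iota:A_b\to J(\widetilde X_b)$, and by \eqref{eqn:theta},
\begin{equation}\label{eqn:weights}
\sum_\mu(\mu\iota)^\ast\Theta_{\widetilde X_b}=|W|\,d_V\,\theta\ .
\end{equation}

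For a Higgs bundle in the fiber over $b$, the vector bundle associated to $V$ acquires a filtration on $\widetilde X_b$. Its quotients are the line bundles given by the maps $\mu\iota$, up to fixed twists \cite{DG}. By Grothendieck--Riemann--Roch and \eqref{eqn:weights}, the inverse of the determinant of cohomology of this vector bundle has class $d_V\theta$. On the other hand, this inverse is the $d_V$-th power of the ample generator of the Picard group of the stack of $G$-bundles \cite{KNR,LS}. The center of $G$ acts trivially on the generator, which therefore descends to $A_b$. Hence \eqref{eqn:theta} is the class considered in the introduction, and in particular it is integral.

\begin{lemma}\label{lem:spectral}
For $b\in\Bcal^\circ$ there are a spectral curve $S$ and a homomorphism $u:A_b\to J(S)$ with $u^\ast\Theta_S=d(G)\theta$.
\end{lemma}

\begin{proof}
Let $V$ be the standard representation if $G$ is classical, and the representation of dimension $7$, $26$, $27$, $56$ or $248$ if $G$ is exceptional. Then $d_V=d(G)$, and the nonzero weights form a single orbit $W\mu$, with multiplicity one. Set $S=\widetilde X_b/W_\mu$. The weight $\mu$ maps $(\pi_\ast T)^W$ to $(\pi_\ast\mathbb G_m)^{W_\mu}$, so $\mu\iota$ factors as $u:A_b\to J(S)$ followed by pullback to $\widetilde X_b$. Hence $(\mu\iota)^\ast\Theta_{\widetilde X_b}=|W_\mu|\,u^\ast\Theta_S$. By $W$-invariance the $|W|/|W_\mu|$ nonzero terms in \eqref{eqn:weights} are equal, and the result follows.
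\end{proof}

\subsection{A local Lefschetz lemma}\label{sec:lefschetz}

In this subsection and in Section \ref{sec:criterion}, $\Bbbk=\ZBbb/q$, sheaves are \'etale sheaves, and Tate twists are trivialized. Unless stated otherwise they are sheaves of $\Bbbk$-modules.

Let $o$ be a point of a smooth variety $B$, and let $B^h$ be the spectrum of the henselization of $\Ocal_{B,o}$. Let $\rho:B^+\to B^h$ be the normalization in an algebraic closure of the function field of $B^h$. The scheme $B^+$ is local, and all its local rings are strictly henselian with algebraically closed residue fields. Consequently, \'etale and Zariski cohomology agree on its open subsets. For a complex $\Fcal$ on $B^+$ and $e\geq0$, set
$$
\HBbb^i_e(\Fcal)=\varinjlim_Z H^i\bigl(B^+\setminus\rho^{-1}(Z),\Fcal\bigr)\ ,
$$
where $Z$ runs over the closed subsets of $B^h$ of codimension greater than $e$. There are restriction maps $\HBbb^i_{e+1}\to\HBbb^i_e$, and $\HBbb_0^i(\Fcal)$ is the generic stalk of $\Hcal^i(\Fcal)$.

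\begin{lemma}\label{lem:lefschetz}
Let $t$ be a function on $B^h$ vanishing at $o$. Let $\Fcal\in D^{\geq0}(B^+)$ be a complex whose restriction to $\{t=0\}$ is zero. Then for $i,e\geq 0$ the map
$$
\HBbb^i_{e+i+1}(\Fcal)\lra\HBbb^i_e(\Fcal)
$$
is zero.
\end{lemma}

\begin{proof}
Let $j$ denote the inclusion of $\{t\neq0\}$, in either $B^+$ or $B^h$. We first consider a special class of sheaves. Let $x\in B^h$ be a point of codimension $c$, let $\varepsilon_x:\rho^{-1}(x)\to B^+$ be the inclusion, and let $\Gcal$ be any sheaf on $\rho^{-1}(x)$. We claim that
\begin{equation}\label{eqn:concentrated}
\HBbb^i_e(j_!j^\ast\varepsilon_{x\ast}\Gcal)=0\qquad\text{for } i\neq e-c\ .
\end{equation}
Write $\Ical$ for the sheaf in question.

The group $\HBbb^i_e(\Ical)$ is the Zariski cohomology of $\Ical$ on the spectral space of points lying over points of codimension at most $e$. On this space $\Ical$ is supported over the closure of $x$, a closed subset of Krull dimension at most $e-c$. By Scheiderer's form of Grothendieck's vanishing theorem \cite{Scheiderer}, the group is zero for $i>e-c$.

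Next, $\rho^{-1}(x)$ is a profinite set of points with algebraically closed residue fields, so $\varepsilon_{x\ast}\Gcal=R\varepsilon_{x\ast}\Gcal$. Since $\rho$ is integral, $\rho_\ast$ is exact and commutes with $j_!$. The Galois module $\rho_\ast\Gcal$ at $x$ is a union of finite ones. It follows that $\rho_\ast\Ical$ is a filtered colimit of complexes
$$
P=j_!j^\ast Rf_\ast\Ecal\ ,
$$
where $f:V\to B^h$ is the inclusion of a regular dense open subset of the closure of $x$, and $\Ecal$ is a local system on $V$. These data descend to an \'etale neighborhood of $o$. The functors $Rf_\ast$ and $j^\ast$ are left exact for the perverse $t$-structure, and so is $j_!$, because $j$ is an affine open immersion \cite[4.1.3]{BBD}. Thus $P[\dim B-c]\in{}^pD^{\geq0}$. If $Z$ has codimension greater than $e$, this gives $H^l_Z(B^h,P)=0$ for $l\leq e-c$. On the other hand $H^\ast(B^h,P)=0$, since the stalk of $P$ at $o$ vanishes. Therefore $H^i(B^h\setminus Z,P)=H_Z^{i+1}(B^h,P)=0$ for $i<e-c$. This proves \eqref{eqn:concentrated}. In particular, every map $\HBbb^i_{e+1}(\Ical)\to\HBbb^i_e(\Ical)$ is zero, because its source or its target is zero.

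We now prove the lemma by induction on $i$, noting that $\HBbb^{-1}_e$ vanishes on $D^{\geq 0}$. The complex $\Fcal$ is a filtered colimit of bounded complexes of constructible sheaves in nonnegative degrees. Applying $j_!j^\ast$ to these, we may assume that $\Fcal$ is itself such a complex. Then $\Hcal^0(\Fcal)$ is pulled back from a finite normal cover of $B^h$, on which it is locally constant along a finite stratification. By going-down, a local section of $\Hcal^0(\Fcal)$ is determined by its germs over the generic points of the strata. Hence there is an embedding
$$
\Hcal^0(\Fcal)\hookrightarrow\bigoplus_x\varepsilon_{x\ast}\Gcal_x
$$
into a finite sum, where we may take each $\Gcal_x$ to be injective. The target is then injective, so the embedding extends to a morphism from $\Fcal$. Applying $j_!j^\ast$ gives a distinguished triangle $\Fcal\to\Ical\to\Qcal$, in which $\Ical$ is a finite sum of sheaves as in \eqref{eqn:concentrated}, and $\Qcal\in D^{\geq0}$ vanishes on $\{t=0\}$.

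A class in $\HBbb^i_{e+i+1}(\Fcal)$ maps to zero in $\HBbb^i_{e+i}(\Ical)$. Its image in $\HBbb^i_{e+i}(\Fcal)$ therefore comes from $\HBbb^{i-1}_{e+i}(\Qcal)$. By induction this last group maps to zero in $\HBbb^{i-1}_e(\Qcal)$, which completes the proof.
\end{proof}

\section{The divisibility criterion}\label{sec:criterion}

Throughout this section we keep the hypotheses of Theorem \ref{thm:criterion}. The branches of $B\setminus B^\circ$ at $o$ are defined on $B^h$, so we may take the $t_s$ to be functions on $B^h$.

\subsection{A family of nodal curves}\label{sec:family}

By spreading out, we may assume that $C$ and $u$ are defined over a finite extension $K'$ of $\CBbb(B)$. We may also assume that $C$ has positive genus. Enlarge $K'$ so that $C$ has a rational point, and so that the $q^2$-torsion points of $\Acal$ and of $J(C)$ are rational. Let $B'$ be the normalization of $B$ in $K'$. After enlarging $K'$ again, there is a proper birational morphism $Y\to B'$, with $Y$ smooth, over which $C$ extends to a family of stable pointed curves $\varpi:\Ccal\to Y$ (see \cite[2.24]{deJong}). The sheaf $R^1\varpi_\ast(\ZBbb/q^2)$ is then a subsheaf of the constant sheaf with value $H^1(C,\ZBbb/q^2)$, and similarly modulo $q$.

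Choose $o'\in B'$ over $o$, and a general base point near $o'$. Then $u$ induces a map $u:\Gamma\to H^1(C,\ZBbb)$, and up to sign,
\begin{equation}\label{eqn:cup}
\psi(a,\eta)=\int_C u(a)\cup u(\eta)\ .
\end{equation}
For a point $y$ of $Y$, let $C_y$ be the fiber of $\varpi$, and set $I(y)=\{s\mid t_s(y)=0\}$.

\begin{lemma}\label{lem:extension}
Suppose the image of $y$ in $B'$ is sufficiently close to $o'$. Then:
\begin{enumerate}
\item each $u(a_s)$ mod $q^2$ lies in $H^1(C_y,\ZBbb/q^2)$;
\item for $s\in I(y)$, this class vanishes on the normalization of $C_y$;
\item if $|I(y)|\leq e(q)$, then $u(\eta)$ mod $q$ lies in $H^1(C_y,\Bbbk)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a disk in $Y$ centered at $y$ such that, over the punctured disk, the curves are smooth and $u$ is defined. Since $B'$ is normal, we may join the punctured disk to the base point inside a small neighborhood of $o'$. The monodromies along the disk are unipotent, and their logarithms satisfy $uN_\Acal=N_Cu$. By \eqref{eqn:monodromy},
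$$
N_\Acal(x)=\sum_{s\in I(y)}m_s\,v_s(x)\,a_s\ ,\qquad m_s\neq0\ .
$$
By the Picard--Lefschetz formula, $\ker N_C=H^1(C_y,\ZBbb)$, and the image of $N_C$ vanishes on the normalization of $C_y$.

Each $a_s$ lies in $\ker N_\Acal$, which gives (1). As the $v_s$ are independent, a nonzero multiple of $a_s$ lies in the image of $N_\Acal$ for $s\in I(y)$. The integral cohomology of the normalization is torsion free, so (2) follows. For (3), the hypothesis of Theorem \ref{thm:criterion} provides $\xi\in\Gamma$ with $qv_s(\xi)=v_s(\eta)$ for all $s\in I(y)$. Then $\eta-q\xi\in\ker N_\Acal$.
\end{proof}

On an \'etale neighborhood where the $t_s$ are defined, conditions (1)--(3) are constructible. They therefore hold at all geometric points over the henselization of $B'$ at $o'$. Choose a $B$-morphism $B^+\to B'$ taking the closed point to $o'$. From now on we replace $Y$ and $\Ccal$ by their pullbacks to $B^+$. The resulting morphism $\sigma:Y\to B^+$ is proper, and it is an isomorphism over the generic point. For a complex $\Fcal$ on $Y$ we write $\HBbb^i_e(\Fcal)=\HBbb^i_e(R\sigma_\ast\Fcal)$.

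\subsection{A complex of group homology}

Write $qa=\sum_sc_sa_s$ with $c_s\in\ZBbb$. Let $D=(\ZBbb/q^2)^n$, with standard generators $g_1,\ldots,g_n$, and consider the subgroups
$$
M=\Bigl\{(x_s)\in D\Bigm|\sum_s x_s\equiv0\bmod q\Bigr\}\ ,\qquad D_I=\langle g_s\mid s\notin I\rangle\ .
$$
By Lemma \ref{lem:extension} (1), the classes $c_su(a_s)$ define a section of $R^1\varpi_\ast M$. Since $\varpi$ has a section, this comes from an $M$-torsor on $\Ccal$. Let $\Lcal$ be the associated local system with fiber $\Bbbk[D]$, and set $\Mcal=R^2\varpi_\ast\Lcal$. This is a sheaf of $\Bbbk[D]$-modules with stalks
$$
\Mcal_y=\bigoplus_{C'}\Bbbk[D/D_{C'}]\ .
$$
Here $C'$ runs over the components of the normalization of $C_y$, and $D_{C'}$ is the monodromy group of the torsor on $C'$. By Lemma \ref{lem:extension} (2), $D_{C'}\subset D_{I(y)}$.

Let $j_s$ be the inclusion of $\{t_s\neq0\}$ in $Y$, and define
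$$
\Ncal=\Mcal\Big/\sum_s(g_s-1)\,j_{s!}j_s^\ast\Mcal\ .
$$
Its stalks are
\begin{equation}\label{eqn:N}
\Ncal_y=\bigoplus_{C'}\Bbbk[D/D_{I(y)}]\ .
\end{equation}
For a finite $\Bbbk[D]$-module $E$, we set $\Kcal(E)=\Ncal\otimes^L_{\Bbbk[D]}E\in D^{\leq 0}(Y)$.

\begin{lemma}\label{lem:trivial-module}
Suppose that $D$ acts trivially on $E$. Then for $l\geq1$ and $e\geq0$, the map
$$
\HBbb^{-1}_{e+l(l+1)/2}\bigl(\tau_{\geq-l}\Kcal(E)\bigr)\lra\HBbb^{-1}_e\bigl(\tau_{\geq-l}\Kcal(E)\bigr)
$$
is zero.
\end{lemma}

\begin{proof}
Write $\Hcal^{-i}$ for the cohomology sheaves of $\Kcal(E)$. Let $\Vcal$ be the sheaf of $D$-coinvariants of $\Ncal$; its stalk at $y$ is $\bigoplus_{C'}\Bbbk$. The projection $\Ncal\to\Vcal$ induces
$$
\Hcal^{-i}\lra\Vcal\otimes H_i(D,E)\ .
$$
By \eqref{eqn:N} and Shapiro's lemma, its stalk at $y$ is a sum of copies of the natural map $H_i(D_{I(y)},E)\to H_i(D,E)$.

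The standard periodic complex computing $H_\ast(\ZBbb/q^2,\Bbbk)$ has zero differential. Hence $H_i(D,E)$ is a sum of copies of $E$, indexed by the $n$-tuples $(i_1,\ldots,i_n)$ of nonnegative integers with sum $i$. The group $H_i(D_I,E)$ maps isomorphically onto the sum of those copies for which $i_s=0$ for all $s\in I$. It follows that $\Hcal^{-i}$ is a direct sum indexed by these tuples, and that a summand vanishes on $\{t_s=0\}$ whenever $i_s>0$.

Thus for $i\geq1$, every summand vanishes on one of the divisors $\{t_s=0\}$. By proper base change, the same holds after applying $R\sigma_\ast$. Lemma \ref{lem:lefschetz} now shows that
\begin{equation}\label{eqn:layer}
\HBbb^{-1}_{e+i}(\Hcal^{-i}[i])\lra\HBbb^{-1}_e(\Hcal^{-i}[i])
\end{equation}
is zero for all $e\geq 0$ and $i\geq1$.

Since $\HBbb_e^{-1}(\Hcal^0)=0$, a class of degree $-1$ in $\tau_{\geq-l}\Kcal(E)$ lifts to the truncation in degrees $[-l,-1]$. By \eqref{eqn:layer}, a class in the truncation in degrees $[-l,-i]$ lifts to the one in degrees $[-l,-i-1]$, once $e$ has been lowered by $i$. After lowering $e$ by $1+2+\cdots+l$, the class is therefore zero.
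\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}

Identify $\Bbbk[D/M]$ with $\Bbbk[\zeta]/(\zeta^q-1)$, each $g_s$ acting by $\zeta$. Let $E_i$ be its quotient by $(\zeta-1)^i$. Then $E_0=0$ and $E_\kappa=\Bbbk[D/M]$, and $D$ acts trivially on $E_i'=\ker(E_{i+1}\to E_i)$.

Since $\Lcal$ comes from an $M$-torsor, $\Lcal\otimes_{\Bbbk[D]}E_\kappa$ is the constant sheaf $E_\kappa$. The unit $\Bbbk\to E_\kappa$, the projection formula, and the maps $R\varpi_\ast\Lcal[2]\to\Mcal\to\Ncal$ give a morphism
\begin{equation}\label{eqn:trace}
R\varpi_\ast\Bbbk[2]\lra R\varpi_\ast E_\kappa[2]=R\varpi_\ast\Lcal[2]\otimes^L_{\Bbbk[D]}E_\kappa\lra\Kcal(E_\kappa)\ .
\end{equation}
At the generic point $\Ncal=\Bbbk$, so there $\Kcal(E_\kappa)$ computes the homology of the group $M$. In degree $-1$, the generic stalk of \eqref{eqn:trace} is, up to sign, the composition
$$
H^1(C,\Bbbk)\simeq H_1(C,\Bbbk)\lra H_1(M,\Bbbk)=M/qM
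$$
of Poincar\'e duality with the monodromy of the torsor.

The locus in $B^h$ where more than $e(q)$ of the $t_s$ vanish has codimension greater than $e(q)$. Over its complement, $u(\eta)$ is a section of $R^1\varpi_\ast\Bbbk$, by Lemma \ref{lem:extension} (3). As $\varpi$ has a section, it lifts to a class in $\HBbb^{-1}_{e(q)}(R\varpi_\ast\Bbbk[2])$. Let
$$
z\in\HBbb^{-1}_{e(q)}\bigl(\Kcal(E_\kappa)\bigr)
$$
be its image under \eqref{eqn:trace}. The homomorphism $M\to\Bbbk$, $(x_s)\mapsto q^{-1}\sum_s x_s$, takes the class of the torsor to $u(a)$ mod $q$. By \eqref{eqn:cup}, it takes the generic germ of $z$ to $\pm\psi(a,\eta)$ mod $q$. It is therefore enough to show that this germ is zero.

Set $e_i=\sum_{l=1}^{\kappa-i}l(l+1)/2$, so that $e_0=e(q)$ and $e_\kappa=0$. We claim that for $0\leq i\leq\kappa$,
\begin{equation}\label{eqn:claim}
z\text{ maps to zero in }\HBbb^{-1}_{e_i}\bigl(\tau_{\geq-(\kappa-i+1)}\Kcal(E_i)\bigr)\ .
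\end{equation}
This is trivial for $i=0$. Assume it holds for some $i<\kappa$, and put $l=\kappa-i$. Let $\Fcal$ be the fiber of $\Kcal(E_{i+1})\to\tau_{\geq-l-1}\Kcal(E_i)$. By assumption, the image of $z$ in $\HBbb^{-1}_{e_i}(\Kcal(E_{i+1}))$ lifts to $\Fcal$. There is a distinguished triangle
$$
\Kcal(E_i')\lra\Fcal\lra\tau_{\leq-l-2}\Kcal(E_i)\ ,
$$
so that $\tau_{\geq-l}\Fcal\simeq\tau_{\geq-l}\Kcal(E_i')$. Hence the image of $z$ in $\HBbb^{-1}_{e_i}(\tau_{\geq-l}\Kcal(E_{i+1}))$ comes from $\HBbb^{-1}_{e_i}(\tau_{\geq-l}\Kcal(E'_i))$. Since $e_i=e_{i+1}+l(l+1)/2$, Lemma \ref{lem:trivial-module} gives \eqref{eqn:claim} for $i+1$.

For $i=\kappa$, \eqref{eqn:claim} says that the generic germ of $z$ vanishes. This proves the theorem. \qed

\section{Degenerate cameral covers}\label{sec:degenerate}

We return to the Hitchin system, and assume that $G$ is not of type $A$ or $C$. Then $\alpha(\Lambda)=\ZBbb$ for every root $\alpha$. Also, every coroot is primitive in $\Lambda$.

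\subsection{The split cameral cover}

Choose a very general $\beta\in H^0(X,K_X)\otimes\tfrak$, and let $b_0\in\Bcal$ be its image. As $\alpha$ runs over the positive roots, the one-forms $\alpha(\beta)$ have simple and pairwise disjoint zeros. Index all these zeros by a set $\Sigma$. For $r\in\Sigma$, let $p_r\in X$ be the zero, $\alpha_r$ the corresponding positive root, and $s_r\in W$ its reflection. Each positive root occurs for $2g-2\geq2$ values of $r$.

The curve $\widetilde X_{b_0}$ is the union of the graphs $X_w$ of the sections $w\beta$, for $w\in W$. The components $X_w$ and $X_{ws_r}$ meet in a node over $p_r$, and there are no other singularities.

Near $\beta(p_r)$, the quotient map by $W$ has the form $(y,y')\mapsto(y^2,y')$, with $y=\alpha_r$. Thus for $b$ near $b_0$ the cameral cover is locally given by $y^2=f_r(z,b)$, where $z$ is a coordinate at $p_r$ and $f_r(\cdot,b_0)$ has a double zero. Let $t_r(b)$ be the critical value of $f_r(\cdot,b)$. Then $t_r$ is a smoothing parameter for all the nodes over $p_r$. Near $b_0$, the complement of $\Bcal^\circ$ is given by $\prod_r t_r=0$.

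\begin{lemma}\label{lem:parameters}
Let $I\subset\Sigma$. If the coroots $\alpha_r^\vee$, $r\notin I$, span $\tfrak$, then the differentials $dt_s$, $s\in I$, are linearly independent at $b_0$.
\end{lemma}

\begin{proof}
The derivative of the quotient map along $\beta$ gives an exact sequence
$$
0\lra K_X\otimes\tfrak\lra\bigoplus_iK_X^{d_i}\lra\bigoplus_{r\in\Sigma}\CBbb_{p_r}\lra0\ .
$$
In the coordinates above, the map to $\CBbb_{p_r}$ evaluates the variation of $f_r$ at $p_r$. On global sections it is therefore $dt_r$. The coboundary $\CBbb^\Sigma\to H^1(X,K_X\otimes\tfrak)=\tfrak$ takes the $r$-th basis vector to the residue of a local meromorphic lift, which is a nonzero multiple of $\alpha_r^\vee$. The image of $(dt_r)_{r\in \Sigma}$ is the kernel of this coboundary. Under the hypothesis, this kernel surjects onto $\CBbb^I$.
\end{proof}

\subsection{Vanishing cycles}

Take $b\in\Bcal^\circ$ near $b_0$. Let $\delta_r\in H_1(\widetilde X_b,\ZBbb)$ be the vanishing cycle of the node of $X_1$ over $p_r$, oriented as a boundary component of the part of $\widetilde X_b$ corresponding to $X_1$. Then
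\begin{equation}\label{eqn:delta}
\sum_r\delta_r=0\ ,\qquad s_r\delta_r=-\delta_r\ ,
\end{equation}
and the cycles $w\delta_r$ are mutually orthogonal.

For $x\in\Gamma\subset H^W$, the intersection $\delta_r\cdot x\in\Lambda$ is anti-invariant under $s_r$. We may therefore define $v_r\in\Hom(\Gamma,\ZBbb)$, an element $a_r$, and a positive integer $k_r$ by
$$
\delta_r\cdot x=v_r(x)\,\alpha_r^\vee\ ,\qquad a_r=\tfrac12\nm(\delta_r\otimes\alpha_r^\vee)\ ,\qquad k_r=\tfrac12(\alpha_r^\vee,\alpha_r^\vee)\ .
$$

\begin{proposition}\label{prop:cycles}
The elements $a_r$ lie in $\Gamma$, and $v_r(a_{r'})=0$ for all $r,r'$. Moreover:
\begin{enumerate}
\item the monodromy around $t_r=0$ is $x\mapsto x\pm v_r(x)a_r$;
\item $\theta(a_r,x)=k_rv_r(x)$;
\item the image of $(v_r):\Gamma\to\ZBbb^\Sigma$ is $\{(n_r)\mid\sum_rn_r\alpha_r^\vee=0\}$;
\item the rational linear relations among the $a_r$ are exactly
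$$
\sum_r\alpha_r(\lambda)\,a_r=0\ ,\qquad\lambda\in\Lambda\otimes\QBbb\ .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eqn:delta}, $\nm(\delta_r\otimes\lambda)=-\nm(\delta_r\otimes s_r\lambda)$, and so $\nm(\delta_r\otimes\lambda)=\alpha_r(\lambda)a_r$. Taking $\lambda\in\Lambda$ with $\alpha_r(\lambda)=1$ and using \eqref{eqn:sandwich}, we find $a_r\in\Gamma$. The orthogonality of the vanishing cycles gives $v_r(a_{r'})=0$.

By the Picard--Lefschetz formula, the monodromy in (1) adds to $x$ the element
$$
\pm\sum_{w\in W/\langle s_r\rangle}w\delta_r\otimes(w\delta_r\cdot x)=\pm v_r(x)a_r\ .
$$
For (2), the invariance of $x$ gives $\theta(a_r,x)=\frac12\langle\delta_r\otimes\alpha_r^\vee,x\rangle=k_rv_r(x)$.

We turn to (3). The image is contained in the stated lattice by \eqref{eqn:delta}. Choose $\Sigma_0\subset\Sigma$ consisting of one index for each simple root. An element of the lattice is determined by its coordinates outside $\Sigma_0$. So it suffices to find, for each $r\notin\Sigma_0$, an element $x\in\Gamma$ with $v_r(x)=\pm1$ and $v_{r'}(x)=0$ for all other $r'\notin\Sigma_0$.

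Write $s_r$ as a product of simple reflections. This gives a loop in the dual graph of $\widetilde X_{b_0}$ which goes from $X_1$ to $X_{s_r}$ through the node over $p_r$, and returns through nodes indexed by $\Sigma_0$. Lift it to $\gamma\in H_1(\widetilde X_b,\ZBbb)$. Let $x=\nm(\gamma\otimes\lambda)$, where $\alpha_r(\lambda)=1$. Then
$$
\delta_{r'}\cdot x=\sum_{w\in W}(w^{-1}\delta_{r'}\cdot\gamma)\,w\lambda\ .
$$
For $r'=r$ this equals $\pm(\lambda-s_r\lambda)=\pm\alpha_r^\vee$, and for the other $r'\notin\Sigma_0$ it is zero. This proves (3).

Finally, $\theta$ is nondegenerate. By (2) and (3), $\sum_r y_ra_r=0$ if and only if there is a rational weight $\mu$ with $k_ry_r=\mu(\alpha_r^\vee)$ for all $r$. Writing $\mu=(\lambda,\cdot)$, this becomes $y_r=\alpha_r(\lambda)$.
\end{proof}

\begin{lemma}\label{lem:picard}
For very general $b\in\Bcal$, $\End(A_b)=\ZBbb$. In particular, every Hodge class in $H^2(A_b,\QBbb)$ is a multiple of $\theta$.
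\end{lemma}

\begin{proof}
The rational endomorphisms of the very general fiber form a local system on $\Bcal^\circ$ with finite monodromy. The local monodromy at $b_0$ is unipotent, so it commutes with any such endomorphism $f$. By Proposition \ref{prop:cycles}, each $a_r$ is an eigenvector of $f$, say with eigenvalue $\epsilon_r\in\QBbb$. Apply $f$ to the relations in (4). We obtain a linear map $L$ of $\Lambda\otimes\QBbb$ with $\alpha_r\circ L=\epsilon_r\alpha_r$ for all $r$. The simple roots form a basis and the highest root involves all of them, so the $\epsilon_r$ are all equal. After subtracting a scalar we may assume $f(a_r)=0$ for all $r$, and we must show that $f=0$.

Restrict to a disk through $b_0$ meeting the discriminant only at $b_0$. The identity component of $(\Pic^0(\widetilde X_b)\otimes\Lambda)^W$ is a semi-abelian scheme over the disk, isogenous to $A_b$ away from the center. A multiple of $f$ extends to it \cite[I.2.7]{FC}, and it suffices to prove that this extension vanishes on the central fiber $P$.

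Up to isogeny, $P$ is an extension of $J(X)\otimes\Lambda$ by a torus whose rational first homology is spanned by the $a_r$. Since $f$ kills the torus, its image is an abelian subvariety $P'\subset P$. Each character of the torus defines an extension class in $J(X)\otimes\Lambda^\ast$, and the pullback of this class to $P'$ is trivial. Two indices $r,r'$ with $\alpha_r=\alpha_{r'}=\alpha$ give a loop of length two in the dual graph. The corresponding extension class is a nonzero multiple of $(p_r-p_{r'})\otimes\alpha$.

We can choose $r,r'$ so that $p_r-p_{r'}$ generates a Zariski dense subgroup of $J(X)$. Indeed, $J(X)$ has only countably many algebraic subgroups. The zeros of a very general one-form include a very general pair of points if $X$ is not hyperelliptic, and a very general conjugate pair if it is. In either case the differences of such pairs generate $J(X)$. As the roots span $\Lambda^\ast\otimes\QBbb$, the extension classes generate a dense subgroup of $J(X)\otimes\Lambda^\ast$. Thus $P'\to J(X)\otimes\Lambda$ is zero, and so $P'=0$.
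\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\gamma_1,\gamma_2,\ldots$ be the simple roots, numbered as in Bourbaki, and let $\gamma_0$ be the highest root. Write
\begin{equation}\label{eqn:affine}
\gamma_0^\vee=\sum_{i\geq 1}n_i\gamma_i^\vee\ .
\end{equation}
For each maximal prime power $q$ dividing $d(G)$, the table below gives an index $j$ such that $\gamma_j$ is long and $n_j=q$. It also gives a lower bound $\nu$ for the number of positive coroots in which the coefficient of $\gamma_j^\vee$ is prime to $q$.
$$
\begin{array}{c|c|cc|cc|cc|ccc}
G & \Spin(N),\ G_2 & F_4&F_4 & E_6&E_6 & E_7&E_7 & E_8&E_8&E_8\\ \hline
q & 2 & 2&3 & 2&3 & 3&4 & 3&4&5\\
j & 2 & 1&2 & 2&4 & 3&4 & 2&3&5\\
\nu & 4 & 8&6 & 20&18 & 30&32 & 56&42&40
\end{array}
$$
The bounds $\nu$ come from counting the coroots with coefficient one; in types $B_m$ and $D_m$ there are $4(m-2)$ of these. The one exception is $E_7$ with $q=4$, where we count $24$ coroots with coefficient one and $8$ with coefficient three. Comparing with \eqref{eqn:e}, we have in every case
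\begin{equation}\label{eqn:enough}
(2g-2)\,\nu\geq2\nu>e(q)\ .
\end{equation}

Fix a column of the table. For $r\in\Sigma$, let $c_r$ be the coefficient of $\gamma_j$ in $\alpha_r$, and set
$$
\Sigma_1=\{r\in\Sigma\mid c_r\not\equiv0\bmod q\}\ .
$$
Since $\gamma_0$ and $\gamma_j$ are both long, the coefficient of $\gamma_j$ in $\gamma_0$ is $q$. Hence the indices belonging to the roots $\gamma_i$, $i\neq j$, including $\gamma_0$, all lie outside $\Sigma_1$. The coroots of these roots generate the sublattice $\Lambda'\subset\Lambda$ of index $q$ on which the coefficient of $\gamma_j^\vee$ is divisible by $q$. We now verify the hypotheses of Theorem \ref{thm:criterion}.

\medskip\noindent\emph{The degeneration.}
Each root occurs for at least two indices. So by Lemma \ref{lem:parameters}, for every $r\notin\Sigma_1$ the differentials $dt_s$, $s\in\Sigma_1\cup\{r\}$, are independent at $b_0$. We can therefore choose a point $o$ near $b_0$ at which $t_r=0$ exactly for $r\in\Sigma_1$. The functions $t_s$, $s\in\Sigma_1$, are part of a system of coordinates at $o$, and the local monodromy is given by Proposition \ref{prop:cycles} (1).

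\medskip\noindent\emph{The functionals.}
Since $\Lambda'$ has finite index, Proposition \ref{prop:cycles} (3) shows that the $v_s$, $s\in\Sigma_1$, are linearly independent. Let $I\subset\Sigma_1$ have at most $e(q)$ elements. By \eqref{eqn:enough} there is an index $r\notin I$ such that $\alpha_r^\vee$ generates $\Lambda/\Lambda'$. The coroots indexed by $\Sigma\setminus I$ therefore generate $\Lambda$. By Proposition \ref{prop:cycles} (3) again, $\Gamma\to\ZBbb^I$ is surjective.

\medskip\noindent\emph{The classes $a$ and $\eta$.}
Apply Proposition \ref{prop:cycles} (4) to the $j$-th fundamental coweight. This gives $\sum_rc_ra_r=0$, and hence
$$
a:=-\sum_{r\notin\Sigma_1}\frac{c_r}{q}\,a_r\in\Gamma\qquad\text{satisfies}\qquad qa=\sum_{s\in\Sigma_1}c_sa_s\ .
$$
For each $i\geq0$, choose an index $r_i$ with $\alpha_{r_i}=\gamma_i$. By \eqref{eqn:affine} and Proposition \ref{prop:cycles} (3), there is $\eta\in\Gamma$ with $v_{r_0}(\eta)=-1$, $v_{r_i}(\eta)=n_i$ for $i\geq1$, and $v_r(\eta)=0$ for all other $r$. Among the $r_i$, only $r_j$ lies in $\Sigma_1$, and $v_{r_j}(\eta)=q$. Thus $q$ divides $v_s(\eta)$ for all $s\in\Sigma_1$. Moreover, $c_{r_j}=k_{r_j}=1$, so by Proposition \ref{prop:cycles} (2),
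\begin{equation}\label{eqn:one}
\theta(a,\eta)=\frac1q\sum_{s\in\Sigma_1}c_sk_sv_s(\eta)=1\ .
\end{equation}

\medskip
Now let $b$ be very general, and let $u:A_b\to J(C)$ be a homomorphism. By Lemma \ref{lem:picard}, $u^\ast\Theta_C=m\theta$ with $m\in\QBbb$. The class $\psi=m\theta$ is integral and monodromy invariant, and $m=\psi(a,\eta)$ by \eqref{eqn:one}. Hence $m$ is an integer, and Theorem \ref{thm:criterion} shows that $q$ divides $m$. As this holds for every maximal prime power dividing $d(G)$, we conclude that $d(G)$ divides $m$. The last assertion of the theorem is Lemma \ref{lem:spectral}. \qed

\section{Duality}\label{sec:duality}

For an abelian variety $A$, there is a canonical isomorphism $H_2(A^\vee,\ZBbb)\simeq H^2(A,\ZBbb)$ which preserves Hodge classes. Up to translation, a morphism $C\to A^\vee$ is the same as a homomorphism $J(C)\to A^\vee$, or dually, a homomorphism $u:A\to J(C)$. With the usual sign convention, the image of the fundamental class of $C$ corresponds to $u^\ast\Theta_C$.

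\begin{proof}[Proof of Corollary \ref{cor:hodge}]
The class $\theta$ is integral, and it is primitive by \eqref{eqn:one}. By Lemma \ref{lem:picard}, the group of Hodge classes in $H_2(A_b^\vee,\ZBbb)$ is therefore $\ZBbb\theta$. Apply Theorem \ref{thm:main} to the normalizations of the irreducible curves in $A_b^\vee$. It shows that the algebraic classes form the subgroup $d(G)\ZBbb\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:factor}]
Suppose there is an isogeny of degree $k$ prime to $\ell$ from $A_b\times A'$ to a product of Jacobians $J$. Dualizing, we obtain homomorphisms $A_b^\vee\to J\to A_b^\vee$ whose composition is multiplication by $k$. By a theorem of Beckmann and de Gaay Fortman \cite{BdGF}, every Hodge class in $H_2(J,\ZBbb)$ is algebraic. Hence $k^2\theta$ is algebraic on $A_b^\vee$, contradicting Corollary \ref{cor:hodge}.
\end{proof}

\begin{remark}
For $m\geq4$, the Hitchin fiber for $\SO(2m)$ is a Prym variety $P(S,\overline S)$, whose principal polarization is half the restriction of $\Theta_S$ \cite{Hitchin:87}. By Lemma \ref{lem:spectral}, this polarization pulls back to $\theta$ on the spin fiber. Theorem \ref{thm:main} therefore also shows that, for every $X$ and very general $b$, each curve in $P(S,\overline S)$ is an even multiple of the minimal class.
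\end{remark}

\end{document}
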